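\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\F}{\mathrm{F}}
\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{Assumption}[theorem]{Notation and Assumptions}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

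\title{Deformation of Cycle Classes and the Standard Conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that Grothendieck's standard conjectures over $\C$ are equivalent
to the variational Hodge conjecture together with the algebraicity of the
K\"unneth projectors. They are also equivalent to the variational Hodge
conjecture for complements of relative normal crossing divisors. In mixed
characteristic, we prove that the $p$-adic variational Hodge conjecture by
itself implies all the standard conjectures in characteristic zero, which
strengthens a theorem of Maulik and Poonen. In characteristic $p$, the
variational Tate conjecture is shown to be equivalent to the standard
conjecture of Lefschetz type. The proofs deform linear combinations of graphs
of permutation automorphisms and of powers of Frobenius.
\end{abstract}
\maketitle
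\tableofcontents

\section{Introduction}
Consider a smooth projective family $\pi:\cX\to S$ of complex varieties,
with $S$ smooth, connected and quasi-projective, and a global section
$\xi$ of $\R^{2r}\pi_*\Q$. Grothendieck conjectured that if $\xi_0$ is
algebraic for one point $0\in S$, then some cycle on $\cX$ with rational
coefficients has class $\xi_s$ on every fiber~\cite[footnote~13]{GrDR}.
This is the \emph{variational Hodge conjecture}.

Bloch proved it for classes of semi-regular local complete
intersections~\cite{Bloch}. Lyu and Pan treat the graph of an automorphism
under an infinitesimal Torelli hypothesis, both over $\C$ and in mixed
characteristic~\cite{LP}. Here we show that the same deformation problem
for \emph{linear combinations} of graphs governs the standard conjectures
for arbitrary varieties.

Let $X$ be smooth and projective of dimension $n$, with an ample class $L$.
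The \emph{Lefschetz standard conjecture} $B(X)$ asserts that the inverse of
\[
 L^{n-d}:\Ho^d(X)\xrightarrow{\ \sim\ }\Ho^{2n-d}(X)
\]
is induced by an algebraic cycle on $X\times X$ for each $d<n$. The
\emph{K\"unneth standard conjecture} $C(X)$ asserts that the projectors
$\Ho^*(X)\to\Ho^d(X)$ are algebraic~\cite{GrSC}. Over $\C$, the conjecture
$B$ for all varieties implies all the standard conjectures, and it is
equivalent to the equality of homological and numerical
equivalence~\cite{Kl68,Kl94}. By a theorem of Andr\'e, it also implies the
variational Hodge conjecture~\cite[Th\'eor\`eme~0.5]{An96}.

Conversely, the variational Hodge conjecture is known to imply the Hodge
conjecture for abelian varieties; see~\cite{Abd} and~\cite[\S6]{An96}. That
argument deforms a variety to one with enough algebraic cycles, so it says
nothing about a rigid variety. As far as we know, no converse to Andr\'e's
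theorem was available for arbitrary varieties. We prove two.

\begin{defi}
A \emph{good family} over $S$ is a morphism
$\pi:\cX\setminus\mathcal D\to S$, where $\cX\to S$ is smooth and projective
and $\mathcal D$ is a relative simple normal crossing divisor, possibly
empty. The \emph{variational Hodge conjecture for good families} is the
statement above with $\cX\setminus\mathcal D$ in place of $\cX$.
\end{defi}

\begin{theorem}\label{thm:complex}
The following statements are equivalent.
\begin{enumerate}
\item $B(X)$ holds for every smooth projective complex variety $X$.
\item The variational Hodge conjecture holds, and $C(X)$ holds for every
smooth projective complex variety $X$.
\item The variational Hodge conjecture holds for good families.
\end{enumerate}
\end{theorem}

The variety $X$ is never deformed. For $(2)\Rightarrow(1)$, we take an
elliptic curve $E$, an ample divisor $Y\subset X\times E$, and the sum map
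$Y^\nu\to E$. For large $\nu$, one isotypic part of the cohomology of the
fibers under the symmetric group is constant, so its projector can be
deformed. For $(3)\Rightarrow(1)$, we deform the determinant of the
vanishing cohomology of a hyperplane section.

The second half of the paper concerns mixed and positive characteristic,
where projective families suffice and no K\"unneth hypothesis is needed.
Let $k$ be a perfect field of characteristic $p$, and put $W=W(k)$ and
$K=W[1/p]$. The \emph{$p$-adic variational Hodge conjecture} is as follows.

\begin{conjecture}[{\cite[Conjecture~9.2]{MP}, \cite{BEK}}]\label{conj:padic}
Let $\cX$ be smooth and projective over $W$, and let $\xi$ be the crystalline
class of a codimension $r$ cycle on the special fiber, viewed in
$\Ho^{2r}_{\DR}(\cX_K/K)$. If $\xi\in\F^r\Ho^{2r}_{\DR}(\cX_K/K)$, then $\xi$
is the class of a cycle on $\cX_K$ with rational coefficients.
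\end{conjecture}

\begin{theorem}\label{thm:padic}
Suppose that, for infinitely many primes $p$, Conjecture~\ref{conj:padic}
holds for all finite fields $k$ of characteristic $p$. Then $B(X)$ holds for
every smooth projective complex variety $X$. Hence all the standard
conjectures hold in characteristic zero.
\end{theorem}

The proof uses the conjecture only when the special fiber is a square
$Y_0\times Y_0$ and the cycle is a polynomial in the graph of Frobenius.
Maulik and Poonen proved that the $p$-adic conjecture implies the variational
Hodge conjecture~\cite[\S9]{MP}. In view of Andr\'e's theorem,
Theorem~\ref{thm:padic} strengthens their conclusion. Combined with the work
of Bloch, Esnault and Kerz~\cite{BEK}, it reduces the standard conjectures to
an algebraization problem in $K$-theory; see Corollary~\ref{cor:BEK}.

Over an algebraically closed field of characteristic $p$, the
\emph{$\ell$-adic variational Tate conjecture} is the variational Hodge
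conjecture with $\R^{2r}\pi_*\Q_\ell(r)$ in place of $\R^{2r}\pi_*\Q$. Morrow
formulated a crystalline version and proved it for divisors in projective
families~\cite{Mor}.

\begin{theorem}\label{thm:charp}
Let $p\neq\ell$ be primes. For $\ell$-adic cohomology, the following
statements are equivalent.
\begin{enumerate}
\item The variational Tate conjecture holds over $\overline{\FF}_p$.
\item $B(X)$ holds for every smooth projective variety $X$ over
$\overline{\FF}_p$.
\item Both conjectures hold over every algebraically closed field of
characteristic $p$.
\end{enumerate}
They follow from the crystalline variational Tate
conjecture~\cite[Conjecture~0.1]{Mor} over $\overline{\FF}_p$.
\end{theorem}

These theorems are implications between conjectures, each of which remains
open. We do not know whether $C(X)$ can be omitted from
Theorem~\ref{thm:complex}(2).

Several ideas come from earlier work. Spreading cycles over the universal
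complete intersection is a method of Voisin~\cite{Vo13}; see also
\cite[\S1]{Mor}. Charles related $B(X)$ to the existence of large families of
cycles on $X$~\cite{Cha}. Proposition~\ref{prop:sum} reflects the Tannakian
formalism for convolution on abelian varieties~\cite{KW}, and
Proposition~\ref{prop:gv} is modeled on the derivative complex of Green and
Lazarsfeld~\cite{GL}. Proposition~\ref{prop:frob} combines the method of Katz
and Messing~\cite{KM} with a variant of Deligne's greatest common divisor
theorem~\cite[\S4.5]{WeilII}. The passage from $B$ to deformation statements
in characteristic $p$, with applications to abelian varieties, was studied by
Andr\'e~\cite{An06} and Milne~\cite{Mil}.

\textbf{Organization.}
Section~\ref{sec:ci} contains the lemmas on complete intersections that are
used throughout. Theorem~\ref{thm:complex} is proved in
Sections~\ref{sec:perm} and~\ref{sec:open}. Section~\ref{sec:frob} constructs
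the Frobenius projectors and proves Theorem~\ref{thm:charp}. We lift these
projectors in Section~\ref{sec:padic} to obtain Theorem~\ref{thm:padic}.

\section{Correspondences on complete intersections}\label{sec:ci}
In this section $\Ho^*$ is Betti, de Rham, $\ell$-adic or rational crystalline
cohomology, according to the ground field. The weak and hard Lefschetz
theorems hold in each case; see~\cite{WeilII,KM} for characteristic $p$.
Unless otherwise stated, varieties are smooth, projective and geometrically
connected. Cycles have rational coefficients and Tate twists are omitted.
We identify a class on $X\times Y$ with the map $\Ho^*(X)\to\Ho^*(Y)$ that it
induces, and call the map \emph{algebraic} if the class is.

Write $B^d(X,L)$ for the statement that some cycle of codimension $d$ on
$X\times X$ induces the inverse of $L^{n-d}:\Ho^d(X)\to\Ho^{2n-d}(X)$, where
$n=\dim X$. Nothing is required of its action in other degrees. The case
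$d=0$ is trivial.

\begin{prop}[{\cite[\S2]{Kl68}, \cite[\S4]{Kl94}}]\label{prop:kleiman}
The conjecture $B(X)$ holds if and only if for each $d<n$ some cycle induces
an isomorphism $\Ho^{2n-d}(X)\to\Ho^d(X)$. In that case $C(X)$ holds,
algebraic endomorphisms of degree zero have rational characteristic
polynomials, and for every ample class $L$ the operator $\Lambda(L)$
completing $L$ and the grading to an $\mathfrak{sl}_2$-triple is algebraic.
\end{prop}

The next lemma allows us to consider only degrees of one parity.

\begin{lemma}\label{lem:parity}
Let $E$ be an elliptic curve with an ample class $M$, and let $d<n$. Then
$B^{d+1}(X\times E,L+M)$ implies $B^d(X,L)$.
\end{lemma}
\begin{proof}
Let $\theta$ be a cycle inverting $(L+M)^{n-d}$ on $\Ho^{d+1}(X\times E)$.
Since $M$ kills $\Ho^1(E)$, we have $\theta(L^{n-d}x\otimes a)=x\otimes a$ for
$x\in\Ho^d(X)$ and $a\in\Ho^1(E)$. Compose $\theta$ with the algebraic
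projector onto $\Ho^*(X)\otimes\Ho^1(E)$ and take the partial trace over $E$;
that is, restrict to the diagonal of $E$ and push forward to $X\times X$. The
resulting cycle sends $L^{n-d}x$ to $-2x$.
\end{proof}

\begin{Assumption}\label{ass:ci}
Let $T$ be a variety with a very ample line bundle $\cL$ of class $L$. Fix
$c\geq1$ with $d=\dim T-c\geq1$, and put
\[
 \cY=\{(x,s)\in T\times\Ho^0(T,\cL)^{\oplus c}\mid s(x)=0\}.
\]
Let $S\subset\Ho^0(T,\cL)^{\oplus c}$ be the open set over which $\cY$ is
smooth. We write $j:Y\hookrightarrow T$ for a fiber over $S$. It is a complete
intersection of dimension $d$, and $j_*j^*=L^c$.
\end{Assumption}

By the Lefschetz theorems, $j^*$ is injective in degrees at most $d$ and
surjective in degrees other than $d$. As $L^c$ is bijective on $\Ho^d(T)$,
there is an orthogonal decomposition
\begin{equation}\label{eq:van}
 \Ho^*(Y)=j^*\Ho^*(T)\oplus V,\qquad V=\Ker j_*\subset\Ho^d(Y).
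\end{equation}
We call the summands the \emph{fixed part} and the \emph{vanishing part}.
They do not change if $T$ is replaced by a smooth complete intersection of
dimension $d+1$ from which $Y$ is cut by the last equation.

The projection $\cY\to T$ is a vector bundle. Homotopy invariance and
localization for Chow groups therefore give the following.

\begin{lemma}\label{lem:chow}
Every cycle on an open subset of $\cY\times\cY$ or $\cY\times T$, or on the
generic fiber of these over $S\times S$ or $S$ respectively, is rationally
equivalent to the pullback of a cycle on $T\times T$.\qed
\end{lemma}

\begin{lemma}\label{lem:extend}
Assume the variational conjecture for $\Ho^*$, in its Hodge, $\ell$-adic or
crystalline form. Let $u$ be an algebraic class on $Y\times Y$ in the image of
$\Ho^*(T\times T)$. Then $u=j^*\theta j_*$ for an algebraic class $\theta$ on
$T\times T$. If $u$ has degree zero and is the identity on $j^*\Ho^d(T)$, then
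$B^d(T,L)$ holds.
\end{lemma}
\begin{proof}
The class $u$ extends to a cohomology class on the total space of the smooth
projective family $\cY_S\times\cY_S\to S\times S$. By the variational
conjecture it is the restriction of a cycle on this total space.
Lemma~\ref{lem:chow} gives $u=(j\times j)^*\theta$, and this class acts as
$j^*\theta j_*$. In the last assertion we may take $\theta$ of codimension
$d$. For $x\in\Ho^d(T)$ we get $j^*\theta L^cx=uj^*x=j^*x$, so
$\theta L^cx=x$.
\end{proof}

\begin{lemma}\label{lem:general}
Let the ground field be $\C$ and let $Y$ be very general. For every algebraic
map $\gamma:\Ho^*(Y)\to\Ho^*(T)$ there is an algebraic endomorphism $\theta$
of $\Ho^*(T)$ such that $\gamma j^*=\theta L^c$.
\end{lemma}
\begin{proof}
Define $(T,\cL)$ over a countable algebraically closed field $k_0\subset\C$.
Take $Y$ to be the fiber at a complex point lying over the generic point of
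$S/k_0$. It is then defined over $K_1=k_0(S)\subset\C$. Up to algebraic
equivalence, $\gamma$ is a cycle on $Y\times T$ defined over a finite Galois
extension $K_2\subset\C$ of $K_1$. Let $\gamma'$ be the average of its
conjugates.

The map $\gamma j^*$ is induced by the cycle $(j\times1)_*\gamma$ on
$(T\times T)_{K_2}$. The conjugates of this cycle are members of one family
of cycles on $T\times T$, whose base is a $k_0$-variety with function field
$K_2$. The base stays irreducible over $\C$, so they all have the same class.
Thus $\gamma j^*=\gamma'j^*$. Since $\gamma'$ is defined over $K_1$,
Lemma~\ref{lem:chow} gives $\gamma'=(j\times1)^*\theta=\theta j_*$. Hence
$\gamma j^*=\theta j_*j^*=\theta L^c$.
\end{proof}

\section{Deformations of permutation automorphisms}\label{sec:perm}
We work over $\C$ and prove $(2)\Rightarrow(1)$ in Theorem~\ref{thm:complex}.

\subsection{The sum map}\label{sub:sum}
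No conjecture is used in this subsection. Let $X$ have dimension $n\geq2$, let
$E$ be an elliptic curve, and let $Y\subset X\times E$ be a smooth very ample
divisor with projection $f:Y\to E$. Put $N=(-1)^n\chi_{\mathrm{top}}(Y)$ and
fix an integer $\nu>\max(N,1)$. Define
\[
 Z=Y^\nu,\qquad g:Z\to E,\qquad g(y_1,\dots,y_\nu)=f(y_1)+\dots+f(y_\nu).
\]
The symmetric group acts on $Z$ and on each fiber $Z_t$ of $g$. Consider the
idempotent
\[
 e=\frac1{\nu!}\sum_{\sigma\in\mathfrak S_\nu}\sgn(\sigma)^{n+1}\sigma .
\]

\begin{prop}\label{prop:sum}
The $\Ho^*(E)$-module $e\Ho^*(Z)$ is free, and the restriction
$e\Ho^*(Z)\to e\Ho^*(Z_t)$ is surjective for every $t\in E$.
\end{prop}
\begin{proof}
We may use complex coefficients. Let $\chi$ be a nontrivial local system of
rank one on $E$. Then $\Ho^*(E,\chi)=0$, and so $\Ho^*(X\times E,\chi)=0$. The
weak Lefschetz theorem gives $\Ho^i(Y,f^*\chi)=0$ for $i<n$, and duality gives
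the same for $i>n$. Hence $\Ho^n(Y,f^*\chi)$ has dimension $N$.

We have $g^*\chi\cong(f^*\chi)^{\boxtimes\nu}$. This isomorphism is
$\mathfrak S_\nu$-equivariant, as one checks at a point of the small diagonal.
The K\"unneth formula gives
$\Ho^*(Z,g^*\chi)=\Ho^n(Y,f^*\chi)^{\otimes\nu}$, where $\sigma$ acts by
$\sgn(\sigma)^n$ times the permutation of the factors. Therefore
\begin{equation}\label{eq:vanish}
 e\Ho^*(Z,g^*\chi)=\textstyle\bigwedge^\nu\Ho^n(Y,f^*\chi)=0 .
\end{equation}

By the decomposition theorem~\cite[6.2.5]{BBD}, the direct summand $e\R g_*\C$
of $\R g_*\C$ is a sum of shifts of simple perverse sheaves. Let $P$ be one of
them. By~\eqref{eq:vanish}, $\Ho^*(E,P\otimes\chi)=0$ for all nontrivial
$\chi$. Thus $P$ is not punctual, and it is the intermediate extension of an
irreducible local system $\mathcal F$ on an open subset of $E$. Since
$\chi_{\mathrm{top}}(E)=0$, the Euler characteristic of $P\otimes\chi$ is
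\[
 \sum_{t\in E}\bigl(\operatorname{rank}\mathcal F-\dim\mathcal F^{I_t}\bigr),
\]
where $I_t$ is the local monodromy group. This sum vanishes, so $\mathcal F$
extends to $E$. As $\pi_1(E)$ is abelian, $\mathcal F$ has rank one. It must be
trivial, for otherwise we could take $\chi=\mathcal F^{-1}$.

Thus $e\R g_*\C\cong M\otimes\C_E$ for a graded vector space $M$. Taking
hypercohomology and stalks gives $e\Ho^*(Z)=M\otimes\Ho^*(E)$ and
$e\Ho^*(Z_t)=M$.
\end{proof}

\subsection{Lefschetz theorems modulo numerical equivalence}
\begin{Assumption}
For the rest of this section we assume the variational Hodge conjecture, and
$C(X)$ for all $X$. The K\"unneth projectors are denoted by $\pi_i$.
\end{Assumption}

We use the results of Jannsen~\cite[Theorem~1, Corollaries~1 and~2]{Jan}.
Motives for numerical equivalence form a semisimple abelian category. Given
$C$, numerically trivial endomorphisms of homological motives are nilpotent,
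and the category of numerical motives is graded and becomes Tannakian after
the usual change of signs.

Choose a fiber functor over some field of characteristic zero. It assigns to
each variety $X$ a graded-commutative algebra $\omega^*(X)$, with K\"unneth
formula and Poincar\'e duality. Algebraic correspondences act on $\omega^*$,
and they act as zero exactly when they are numerically trivial. We need three
properties.
\begin{enumerate}
\item[(a)] An identity between algebraic maps which holds on $\Ho^*$ also
holds on $\omega^*$.
\item[(b)] An algebraic idempotent $u$ of degree zero has the same rank on
$\omega^i(X)$ as on $\Ho^i(X)$. Indeed, both ranks equal $(-1)^i$ times the
intersection number of $u\pi_i$ with the diagonal. In particular
$\dim\omega^i(X)=\dim\Ho^i(X)$.
\item[(c)] For every homogeneous algebraic map $u$ there is an algebraic map
$\gamma$ in the opposite direction with $u\gamma u=u$ on $\omega^*$. This
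follows from semisimplicity.
\end{enumerate}
Our aim is to prove the hard Lefschetz theorem for $\omega^*$.

\begin{lemma}\label{lem:HL}
If $L^{n-d}$ is injective on $\omega^d(X)$, then $B^d(X,L)$ holds.
\end{lemma}
\begin{proof}
By (c) there is an algebraic $\gamma$ with $\gamma L^{n-d}=1$ on
$\omega^d(X)$. Then $u=\pi_d-\gamma L^{n-d}\pi_d$ is numerically trivial,
hence nilpotent. The algebraic map $(1+u+u^2+\cdots)\gamma$ inverts $L^{n-d}$
on $\Ho^d(X)$.
\end{proof}

\begin{lemma}\label{lem:WL}
Let $j:Y\hookrightarrow T$ be as in~\ref{ass:ci}.
\begin{enumerate}
\item The map $j^*:\omega^i(T)\to\omega^i(Y)$ is bijective for $i<d$.
\item If $Y$ is very general, then $j^*$ and $L^c$ have the same kernel on
$\omega^*(T)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $i<d$, the algebraic class $\pi_i\in\Ho^{2d-i}(Y)\otimes\Ho^i(Y)$ is
restricted from $T\times T$. Lemma~\ref{lem:extend} gives
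$\pi_i=j^*\theta j_*$. So $j^*$ is surjective on $\omega^i$ by (a), and
bijective by (b).

For (2), one inclusion follows from $L^c=j_*j^*$. Choose $\gamma$ with
$j^*=j^*\gamma j^*$ on $\omega^*(T)$. By Lemma~\ref{lem:general} we have
$j^*=j^*\theta L^c$ on $\omega^*(T)$, which gives the other inclusion.
\end{proof}

The degree missing from Lemma~\ref{lem:WL}(1) is reached by deforming $e$.

\begin{prop}\label{prop:gv}
Let $Y\subset X\times E$ be as in~\S\ref{sub:sum}, and let
$0\neq\alpha\in\omega^1(E)$. Then multiplication by $f^*\alpha$ gives an exact
sequence
\[
 \omega^{n-2}(Y)\longrightarrow\omega^{n-1}(Y)\longrightarrow\omega^n(Y).
\]
\end{prop}
\begin{proof}
Let $E^\circ\subset E$ be the open set over which $g$ is smooth, and let
$\iota:Z_t\hookrightarrow Z$ be a fiber over $E^\circ$. The class of $e$ on
$Z_t\times Z_t$ is a combination of graphs of automorphisms. It equals its
transpose, so it lies in $e\Ho^*(Z_t)\otimes e\Ho^*(Z_t)$. By
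Proposition~\ref{prop:sum} it is restricted from $Z\times Z$. Apply the
variational Hodge conjecture to $g\times g$ over $E^\circ\times E^\circ$ and
take the closure of the resulting cycle. We obtain a cycle $\Gamma$ on
$Z\times Z$ with
\[
 \iota^*\Gamma\iota_*=e\quad\text{on }\Ho^*(Z_t).
\]

The operator $\iota_*\iota^*$ is multiplication by $g^*[t]$ and commutes with
$e$. Put $\varphi=e\iota_*\iota^*$. Then $\varphi\Gamma\varphi=\varphi$. Hence
$\varphi\Gamma$ is an algebraic idempotent with the same image as $\varphi$,
both on $\Ho^*(Z)$ and on $\omega^*(Z)$. Let $P=e\,\omega^*(Z)$, a module over
$\omega^*(E)$. By (b) and the freeness in Proposition~\ref{prop:sum},
\[
 \dim\,[t]P=\dim\,[t]e\Ho^*(Z)=\tfrac14\dim e\Ho^*(Z)=\tfrac14\dim P .
\]
Choose $\beta\in\omega^1(E)$ with $\beta\alpha=[t]$. Multiplication by $\beta$
maps $\alpha P$ onto $[t]P$ and kills the subspace $[t]P\subset\alpha P$.
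Therefore $\dim\alpha P\geq\frac12\dim P$. Since $\alpha^2=0$, the complex
$(P,\alpha)$ is exact.

On $\Ho^1(E)$ we have $g^*=\sum_a\mathrm{pr}_a^*f^*$, so the same holds on
$\omega^1(E)$. Thus $(\omega^*(Z),g^*\alpha)$ is the $\nu$-th tensor power of
the complex $(\omega^*(Y),f^*\alpha)$, compatibly with $\mathfrak S_\nu$.
Suppose that the latter complex has a nonzero cohomology class $x$ in degree
$n-1$. Then $x^{\otimes\nu}$ is a nonzero cohomology class of the former, and
$\sigma$ multiplies it by $\sgn(\sigma)^{n-1}$. So it is fixed by $e$, which
contradicts the exactness of $(P,\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complex}, $(2)\Rightarrow(1)$]
Let $X$ have dimension $n\geq2$, with a very ample class $L$. We first show:
\begin{equation}\label{eq:top}
 L\text{ is injective on }\omega^{n-1}(X).
\end{equation}
Choose a very ample class $M$ on $E$ and a very general divisor
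$j:Y\hookrightarrow X\times E$ in the product linear system of class $L+M$.
Let $x\in\omega^{n-1}(X)$ satisfy $Lx=0$, and let $0\neq\alpha\in\omega^1(E)$.
In $\omega^*(X\times E)$ we have $(L+M)\alpha x=0$, because $M\alpha=0$.
Lemma~\ref{lem:WL}(2) gives $j^*(\alpha x)=0$. By Proposition~\ref{prop:gv},
$j^*x=f^*\alpha\cdot y$ for some $y\in\omega^{n-2}(Y)$. By
Lemma~\ref{lem:WL}(1), $j^*$ is bijective in degrees $n-2$ and $n-1$, so
$x=\alpha z$ for some $z\in\omega^{n-2}(X\times E)$. Restricting to
$X\times\{0\}$ gives $x=0$. This proves~\eqref{eq:top}.

Now let $1\leq d<n$. Choose very general complete intersections
$Y\subset X'\subset X$ of dimensions $d$ and $d+1$, with $X'=X$ if $d=n-1$.
The restriction $\omega^d(X)\to\omega^d(X')$ is injective by
Lemma~\ref{lem:WL}(1). The restriction $\omega^d(X')\to\omega^d(Y)$ is
injective by~\eqref{eq:top} for $X'$, since $L$ factors through it. By
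Lemma~\ref{lem:WL}(2), $L^{n-d}$ is injective on $\omega^d(X)$.
Lemma~\ref{lem:HL} gives $B^d(X,L)$.
\end{proof}

\section{Quasi-projective families}\label{sec:open}
We remain over $\C$ and drop the assumptions of Section~\ref{sec:perm}.
Removing a divisor allows us to divide $\Ho^*(Y)$ by its fixed part before we
know that the decomposition~\eqref{eq:van} is algebraic.

\begin{prop}\label{prop:det}
Assume the variational Hodge conjecture for good families. In the situation
of~\ref{ass:ci}, let $d$ be even. Then the projector $p_V$ of $\Ho^*(Y)$ onto
the vanishing part is algebraic for general $Y$.
\end{prop}
\begin{proof}
By the remark after~\eqref{eq:van} we may assume $c=1$. We may also assume
that $v=\dim V$ is positive.

\textbf{The open variety.}
Let $\widetilde T$ be the blow-up of $T\times\PP^1$ along $Y\times\{0\}$, with
exceptional divisor $i:P\hookrightarrow\widetilde T$ and projection
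$q:P\to Y$. Let $D_0$ and $D_\infty$ be the strict transforms of
$T\times\{0\}$ and $T\times\{\infty\}$. They are disjoint and isomorphic to
$T$. As $Y$ varies, the complements
$U=\widetilde T\setminus(D_0\cup D_\infty)$ form a good family over $S$. The
kernel $J$ of $\Ho^*(\widetilde T)\to\Ho^*(U)$ is the sum of the Gysin images
of $\Ho^*(D_0)$ and $\Ho^*(D_\infty)$. The algebraic maps
\[
 \kappa=i_*q^*:\Ho^*(Y)\to\Ho^{*+2}(\widetilde T),\qquad
 \rho=-q_*i^*:\Ho^{*+2}(\widetilde T)\to\Ho^*(Y)
\]
commute with monodromy and satisfy
\begin{equation}\label{eq:kappa}
 \rho\kappa=1,\qquad \kappa(j^*\Ho^*(T))\subset J,\qquad
 \rho(J)\subset j^*\Ho^*(T).
\end{equation}
The first relation holds because the normal bundle of $P$ has degree $-1$ on
the fibers of $q$. The second follows from $[P]=[D_\infty]-[D_0]$. The third
holds because $D_\infty$ misses $P$, while $D_0$ meets $P$ transversally in a
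section of $q$.

\textbf{The flat class.}
Let $a=\frac1{v!}\sum_{\sigma\in\mathfrak S_v}\sgn(\sigma)\sigma$, an algebraic
class on $Y^v\times Y^v$. Its component $a_V$ in $V^{\otimes2v}$ is the
projector onto the line $\bigwedge^vV\subset\Ho^*(Y^v)$, since $d$ is even.
Thus $a_V\in\bigwedge^vV\otimes\bigwedge^vV$. By~\eqref{eq:kappa}, the classes
$\kappa^{\otimes2v}(a)$ and $\kappa^{\otimes2v}(a_V)$ have the same
restriction $\xi$ to $U^v\times U^v$. In particular $\xi$ is algebraic.

The group $\Pi=\pi_1(S)$ acts on $V$ by orthogonal transformations. The
vanishing cycles $\delta$ span $V$, and the image of $\Pi$ contains the
reflection in each of them~\cite[Chapters~2 and~3]{VoII}. Let $S'\to S$ be the
double cover defined by $\det:\Pi\to\{\pm1\}$. Then $\xi$ extends to a global
section for the good family with fibers $U_s^v\times U_t^v$ over
$S'\times S'$. By assumption it is the restriction of a cycle on the total
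space.

Take the closure of this cycle in the family with fibers
$\widetilde T_s^v\times\widetilde T_t^v$, restrict it to the original fiber,
and apply $\rho^{\otimes2v}$. We obtain an algebraic class $z$ on
$Y^v\times Y^v$ fixed by $\Ker(\det)\times\Ker(\det)$. Its translates under
$\Pi\times\Pi$ are also algebraic, since they arise in the same way from the
other points of $S'\times S'$ over the base point. The kernel of
$\Ho^*(\widetilde T)^{\otimes2v}\to\Ho^*(U)^{\otimes2v}$ is spanned by tensors
having a factor in $J$. Hence~\eqref{eq:kappa} shows that the component of $z$
in $V^{\otimes2v}$ is $a_V$.

\textbf{Removing the other components.}
Project $z$ to the eigenspace of $\Pi\times\Pi$ for the character
$\det\boxtimes\det$, by averaging its four translates with signs. Then replace
it by $aza$. The new class $z$ is algebraic, and its component in
$V^{\otimes2v}$ is still $a_V$. It lies in $A\otimes A$, where $A$ is the
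$\det$-eigenspace of $\Pi$ in $a\Ho^*(Y^v)$.

By~\eqref{eq:van}, the representation $a\Ho^*(Y^v)$ is the sum of
$\bigwedge^vV$ and of copies of $\bigwedge^bV$ with $b<v$. If the reflection
in $\delta$ sends $w\in\bigwedge^bV$ to $-w$, then $\delta\wedge w=0$. If this
holds for all vanishing cycles and $b<v$, then $w=0$. Hence $A=\bigwedge^vV$,
and so $a_V=z$ is algebraic.

Finally, take the partial trace of $a_V$ over $v-1$ factors. It is an
algebraic endomorphism of $\Ho^*(Y)$ lying in $V\otimes V$. It commutes with
$\mathrm{GL}(V)$ and has trace one, so it equals $\frac1vp_V$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:complex}]
Assume (3), and let $d$ be even with $2\leq d<\dim X$. Apply
Proposition~\ref{prop:det} with $T=X$. The projector $1-p_V$ onto the fixed
part is algebraic and lies in the image of $\Ho^*(X\times X)$. So
Lemma~\ref{lem:extend} gives $B^d(X,L)$. Since $X$ and the very ample class $L$
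are arbitrary, Lemma~\ref{lem:parity} gives the odd degrees. Thus (1) holds.

Assume (1). We prove (3) by Andr\'e's argument. Let
$\cX\setminus\mathcal D\to S$ be a good family, and let $\xi$ be a global
section with $\xi_0$ algebraic. Choose an algebraic class
$z\in\Ho^{2r}(\cX_0)$ restricting to $\xi_0$, and a smooth projective
compactification $\overline\cX$ of $\cX$. The monodromy on $\Ho^{2r}(\cX_0)$ is
semisimple~\cite[4.2.6]{Hodge}, so $\xi_0$ also has an invariant lift to
$\Ho^{2r}(\cX_0)$. This lift is restricted from
$\overline\cX$~\cite[4.1.1]{Hodge}. It differs from $z$ by Gysin images from
the components $D_a$ of $\mathcal D_0$~\cite[8.2.8]{Hodge}. Thus $z$ lies in
the image of the algebraic map
\[
 u:\Ho^{2r}(\overline\cX)\oplus\bigoplus_a\Ho^{2r-2}(D_a)\to\Ho^{2r}(\cX_0).
\]
Under (1), homological and numerical equivalence agree. By Jannsen's theorem
there is an algebraic $\gamma$ with $u\gamma u=u$. The first component of
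$\gamma z$ is an algebraic class on $\overline\cX$ which restricts to $\xi_0$,
hence to every $\xi_s$. This proves (3). Taking $\mathcal D=\emptyset$ and
using Proposition~\ref{prop:kleiman}, we also get (2).
\end{proof}

\section{Frobenius and the variational Tate conjecture}\label{sec:frob}

\subsection{The fixed part over a finite field}
Keep the notation of~\ref{ass:ci}. Let $\lambda\in\Ho^d(T)\otimes\Ho^d(T)$ be
the class inducing the inverse of $L^c$ on $\Ho^d(T)$. Then
$(j\times j)^*\lambda=j^*\lambda j_*$ is the projector onto $j^*\Ho^d(T)$ which
kills $V$ and all other degrees.

\begin{prop}\label{prop:frob}
Suppose that $T$ is defined over a finite field, that $\cL$ is the square of a
very ample line bundle, and that $d$ is odd. Then there are a finite extension
$\FF_q$, a point of $S(\FF_q)$ with fiber $Y$, and a polynomial $Q\in\Q[x]$
such that
\[
 (j\times j)^*\lambda=Q(\Fr)
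\]
in both $\ell$-adic and crystalline cohomology. Here $\Fr$ is the
$q$-Frobenius of $Y$.
\end{prop}
\begin{proof}
After a finite extension, choose a smooth complete intersection $T'\subset T$
of dimension $d+1$ and a Lefschetz pencil on $T'$ cut out by sections of
$\cL$~\cite[5.7]{WeilI}. Let $U\subset\PP^1$ parametrize its smooth members. By
hard Lefschetz, $V$ is the space of vanishing cycles and carries a
nondegenerate alternating form~\cite[\S4.3]{WeilII}. The geometric monodromy
group is open in $\mathrm{Sp}(V)$~\cite[5.10]{WeilI}, hence Zariski dense. So
it contains an element with no eigenvalue $1$ on $V$. This element acts
trivially on $\Ho^d(T)$.

Consequently the set of $\sigma$ in the arithmetic fundamental group of $U$
such that
\[
 \det\bigl(1-\sigma\mid\operatorname{Hom}(\Ho^d(T),V)\bigr)\neq0
\]
is nonempty. It is open and stable under conjugation. By the Chebotarev
density theorem it contains the Frobenius of a closed point. Let $\FF_q$ be
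the residue field of this point and $Y$ its fiber. Then $\Fr$ has no common
eigenvalue on $\Ho^d(T)$ and $V$.

Let $A$ and $AA'$ be the characteristic polynomials of $\Fr$ on $\Ho^d(T)$ and
on $\Ho^*(Y)$. They have rational coefficients~\cite{WeilI} and are the same in
crystalline cohomology~\cite[Theorem~1]{KM}. The eigenvalues in degree $i$ have
absolute value $q^{i/2}$, so $A$ and $A'$ are coprime. Any $Q$ with
$Q\equiv1\pmod A$ and $Q\equiv0\pmod{A'}$ has the required property.
\end{proof}

\subsection{Families over a curve}
We now use $\ell$-adic cohomology over an algebraically closed field $k$ of
characteristic $p$. The proof of $(1)\Rightarrow(3)$ in Section~\ref{sec:open}
used the equality of homological and numerical equivalence, which over $\C$
follows from $B$ by Hodge theory. The next lemma takes its place.

\begin{lemma}\label{lem:fiber}
Let $g:T\to C$ be a surjective morphism from a variety to a curve, both smooth
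and projective, and let $\varphi$ be multiplication by the class of a fiber.
\begin{enumerate}
\item For general $t\in C$, the restriction $\Ho^*(T)\to\Ho^*(T_t)$ has kernel
$\Ker\varphi$, and its image is the space of monodromy invariants.
\item If $B(T)$ holds, every algebraic class in $\im\varphi$ has the form
$\varphi z$ with $z$ algebraic.
\end{enumerate}
\end{lemma}
\begin{proof}
Extend the coefficients to $\overline\Q_\ell$. We use the decomposition and
relative hard Lefschetz theorems~\cite[\S\S5.4, 6.2]{BBD}. Write
$\R g_*\overline\Q_\ell[\dim T]\cong\bigoplus_aP^a[-a]$ with $P^a$ semisimple
and perverse. Then $\Ho^*(T)$ is the sum of the spaces
$\Ho^{a,b}=\Ho^b(C,P^a)$ with $b\in\{-1,0,1\}$. Only the constant summands of
$P^a$ contribute to $b=\pm1$. So $\varphi$ maps $\Ho^{a,-1}$ isomorphically
onto $\Ho^{a,1}$ and kills the other summands. This gives (1).

An ample class acts as $L=L_0+L_1+L_2$, where $L_i$ has bidegree $(2-i,i)$,
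since there are no negative extensions between perverse sheaves. The operator
$L_0$ commutes with $\varphi$, and $L_0^a:\Ho^{-a,b}\to\Ho^{a,b}$ is bijective
for $a\geq0$. Thus $L_0$ and $\varphi$ belong to two commuting
$\mathfrak{sl}_2$-triples, for the gradings $a$ and $b$. Let $\Lambda_0$ and
$\Lambda_\varphi$ be their lowering operators. Then $L_0+\varphi$ satisfies
hard Lefschetz and $\Lambda(L_0+\varphi)=\Lambda_0+\Lambda_\varphi$. Since
$\varphi^2=0$, the operator $\varphi\Lambda(L_0+\varphi)$ is the identity on
$\im\varphi$.

Let $D_\epsilon$ act on $\Ho^{a,b}$ by $\epsilon^b$, and put
\[
 M_\epsilon=D_\epsilon(L+\epsilon^{-2}\varphi)D_\epsilon^{-1}
 =L_0+\varphi+\epsilon L_1+\epsilon^2L_2 .
\]
The operator $\Lambda(M_\epsilon)$ is a rational function of $\epsilon$,
regular at $0$. Hence $\varphi\Lambda(M_\epsilon)$ is bijective on
$\im\varphi$ for all but finitely many $\epsilon$. Conjugation by
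$D_\epsilon$ only rescales $\varphi$. So for a large integer $m$, the operator
\[
 \psi=\varphi\,\Lambda(L+m^2\varphi)
\]
is bijective on $\im\varphi$. The class $L+m^2\varphi$ is ample. By
Proposition~\ref{prop:kleiman}, $\psi$ is algebraic and has rational
characteristic polynomial. By Cayley--Hamilton there is $R\in\Q[x]$ with
$\psi R(\psi)=1$ on $\im\varphi$. For an algebraic class $u\in\im\varphi$, take
$z=\Lambda(L+m^2\varphi)R(\psi)u$.
\end{proof}

\begin{prop}\label{prop:curve}
If $B$ holds for all varieties over $k$, then the variational Tate conjecture
holds for smooth projective families $\pi:\cX\to S$ over smooth connected
$k$-curves.
\end{prop}
\begin{proof}
We may assume that $S$ is affine and $\cX$ is connected. Let $\xi$ be a global
section with $\xi_0$ algebraic. By the Leray spectral sequence it lifts to
$\xi'\in\Ho^{2r}(\cX)$. Let $C$ be the smooth compactification of $S$. By de
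Jong's theorem~\cite[4.1]{dJ}, there are a smooth projective variety $T$, a
morphism $g:T\to C$, and a proper, surjective, generically finite $S$-morphism
$h:g^{-1}(S)\to\cX$. By Lemma~\ref{lem:fiber}(1), some
$\widetilde\xi\in\Ho^{2r}(T)$ agrees with $h^*\xi'$ on the general fibers.

The class $[t]\in\Ho^2_c(S)$ does not depend on $t\in S$. Let $u$ be the image
of $\xi'\cup\pi^*[t]$ under
\[
 \Ho^{2r+2}_c(\cX)\xrightarrow{\ h^*\ }\Ho^{2r+2}_c(g^{-1}(S))
 \longrightarrow\Ho^{2r+2}(T).
\]
For $t=0$, the class $\xi'\cup\pi^*[t]$ is that of a cycle supported on
$\cX_0$. Then $u$ is the class of its refined pullback, so $u$ is algebraic.
For general $t$ we find $u=\varphi\widetilde\xi$, because the product with a
class supported on $T_t$ depends only on the restriction to $T_t$.

Lemma~\ref{lem:fiber} now gives an algebraic class $z$ with
$\varphi z=\varphi\widetilde\xi$, and $z$ agrees with $h^*\xi'$ on the general
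fibers. The cycle $(\deg h)^{-1}h_*(z|_{g^{-1}(S)})$ therefore induces the
section $\xi$ over a dense open subset of $S$, hence over $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:charp}]
Assume (1). Let $X$ be a variety over $\overline\FF_p$, polarized by the square
of a very ample line bundle. For odd $d<\dim X$, Proposition~\ref{prop:frob}
makes $(j\times j)^*\lambda$ algebraic for some $Y$, and Lemma~\ref{lem:extend}
gives $B^d(X,L)$. Lemma~\ref{lem:parity} gives the even degrees. Thus (2)
holds.

The same argument deduces $B$ in crystalline cohomology from the crystalline
conjecture. If $\theta L^{n-d}$ is the identity on crystalline $\Ho^d$, it is
bijective on $\ell$-adic $\Ho^d$, because the two characteristic polynomials
agree~\cite[Theorem~2]{KM}. So (2) follows from
Proposition~\ref{prop:kleiman}.

Assume (2). Every variety is defined over a field of finite transcendence
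degree, so we may prove $B$ over algebraically closed fields $k$ by induction
on that degree. If it is positive, a polarized variety over $k$ is the
geometric generic fiber of a smooth projective family over a curve, defined
over an algebraically closed subfield $k'$ of transcendence degree one less.
The inverse Lefschetz classes form global sections for the fiber square of
this family. They are algebraic at closed points, by $B$ and $C$ over $k'$. By
Proposition~\ref{prop:curve} they are algebraic at the generic point.

Now let $\cX\to S$ be any smooth projective family over $k$, and let $\xi$ be
a global section with $\xi_0$ algebraic. Over an algebraic closure of $k(S)$,
join $0$ to the tautological point of $S$ by an irreducible curve.
Proposition~\ref{prop:curve} for its normalization shows that $\xi$ is
algebraic on the geometric generic fiber. Taking a norm to $k(S)$, dividing by
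the degree and passing to the closure gives the required cycle on $\cX$. This
proves (3), which contains (1).
\end{proof}

\section{\texorpdfstring{$p$}{p}-adic lifting of correspondences}\label{sec:padic}
The idea is to lift the complete intersection of Proposition~\ref{prop:frob}
in two algebraically independent ways.

\begin{proof}[Proof of Theorem~\ref{thm:padic}]
Let $X$ be a complex variety, let $\cL$ be the square of a very ample line
bundle, and let $d<\dim X$ be odd. By Lemma~\ref{lem:parity}, it suffices to
prove $B^d(X,L)$ in this situation.

Spread out $X$ and the very ample bundle over a finitely generated subring
$R\subset\C$. After localizing, $R$ is smooth over $\Z$, the model $X_R$ is
smooth and projective with geometrically connected fibers, and
$\Ho^0(X_R,\cL)$ is free and commutes with base change. Form $\cY$ and $S$ over
$R$ as in~\ref{ass:ci}, with $T=X_R$. The scheme $\Sigma=S\times_RS$ is
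integral and smooth over $\Z$. Let $K_0\subset K_1$ be the function fields of
$R$ and $\Sigma$.

Choose a prime $p$, not invertible in $R$, for which the hypothesis holds.
Apply Proposition~\ref{prop:frob} to a closed fiber of $X_R$ in
characteristic $p$. It gives a point $s_0\in S(\FF_q)$, with fiber
$j_0:Y_0\hookrightarrow X_0$, such that $(j_0\times j_0)^*\lambda=Q(\Fr)$ in
crystalline cohomology. Put $W=W(\FF_q)$ and $K=W[1/p]$.

Choose \'etale coordinates on $\Sigma/\Z$ near $(s_0,s_0)$, and lift their
values to elements of $W$ that are algebraically independent over $\Q$. This
is possible because each residue class is uncountable. By Hensel's lemma we
obtain a $W$-point of $\Sigma$ which lifts $(s_0,s_0)$ and maps
$\operatorname{Spec}K$ to the generic point. It gives an embedding
$K_1\subset K$ and two smooth complete intersections
\[
 j:Y\hookrightarrow X_W,\qquad j':Y'\hookrightarrow X_W
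\]
with the same special fiber $Y_0$.

Let $\lambda_{\DR}\in\Ho^d_{\DR}(X_{K_0})^{\otimes2}$ be the inverse Lefschetz
class. The Lefschetz isomorphism is strictly compatible with the Hodge
filtrations, so $\lambda_{\DR}\in\F^d$. Hence
\[
 \xi=(j\times j')^*\lambda_{\DR}\in\F^d\Ho^{2d}_{\DR}(Y_K\times Y'_K).
\]
The crystalline--de Rham comparison is functorial and respects cup products,
Chern classes and traces~\cite{BO}. It therefore takes $\lambda_{\DR}$ to
$\lambda$, and $\xi$ to $(j_0\times j_0)^*\lambda=Q(\Fr)$.
Conjecture~\ref{conj:padic} for $Y\times_WY'$ shows that $\xi$ is the class of
a cycle on $Y_K\times Y'_K$.

Both this variety and $\xi$ are defined over $K_1$. Over $\overline K$, the
cycle is algebraically equivalent to one defined over a finite Galois
extension of $K_1$. The average of the conjugates of the latter is defined
over $K_1$ and still has class $\xi$. It is a cycle on the generic fiber of
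$(\cY\times\cY)_{K_0}$. By Lemma~\ref{lem:chow}, there is a cycle $\theta$ of
codimension $d$ on $(X\times X)_{K_0}$ with
\[
 (j\times j')^*\theta=(j\times j')^*\lambda_{\DR}.
\]
The maps $j^*$ and $j'^*$ are injective in degree $d$. So the K\"unneth
component of $\theta$ in $\Ho^d_{\DR}\otimes\Ho^d_{\DR}$ is $\lambda_{\DR}$.
Base change along $K_0\subset\C$ gives $B^d(X,L)$.
\end{proof}

\begin{cor}\label{cor:BEK}
Suppose that the following holds for infinitely many primes $p$ and all powers
$q$ of $p$. For every smooth projective scheme $\cX$ over $W(\FF_q)$, each
element of
\[
 \bigl(\varprojlim_mK_0(\cX\otimes\Z/p^m)\bigr)\otimes\Q
\]
has the same crystalline Chern character on the special fiber as some element
of $K_0(\cX)\otimes\Q$. Then the standard conjectures hold in characteristic
zero.
\end{cor}
\begin{proof}
By~\cite[Theorem~1.3]{BEK}, if $p>\dim\cX_0+6$, an element of
$K_0(\cX_0)\otimes\Q$ lifts to the displayed group whenever its Chern character
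lies in $\bigoplus_r\F^r\Ho^{2r}_{\DR}$. The Chern character identifies
$K_0\otimes\Q$ with the rational Chow group, so the hypothesis gives
Conjecture~\ref{conj:padic} for such $\cX$. In the preceding proof
$\dim\cX_0=2d$ is fixed before $p$ is chosen, so we may take $p>2d+6$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Abd} S.~Abdulali, \emph{Algebraic cycles in families of abelian varieties}, Canad. J. Math. \textbf{46} (1994).
\bibitem{An96} Y.~Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES \textbf{83} (1996).
\bibitem{An06} Y.~Andr\'e, \emph{D\'eformation et sp\'ecialisation de cycles motiv\'es}, J. Inst. Math. Jussieu \textbf{5} (2006).
\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).
\bibitem{BO} P.~Berthelot and A.~Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. \textbf{72} (1983).
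\bibitem{Bloch} S.~Bloch, \emph{Semi-regularity and de Rham cohomology}, Invent. Math. \textbf{17} (1972).
\bibitem{BEK} S.~Bloch, H.~Esnault and M.~Kerz, \emph{$p$-adic deformation of algebraic cycle classes}, Invent. Math. \textbf{195} (2014).
\bibitem{Cha} F.~Charles, \emph{Remarks on the Lefschetz standard conjecture and hyperk\"ahler varieties}, Comment. Math. Helv. \textbf{88} (2013).
\bibitem{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996).
\bibitem{Hodge} P.~Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES \textbf{40} (1971) and \textbf{44} (1974).
\bibitem{WeilI} P.~Deligne, \emph{La conjecture de Weil I}, Publ. Math. IH\'ES \textbf{43} (1974).
\bibitem{WeilII} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980).
\bibitem{GL} M.~Green and R.~Lazarsfeld, \emph{Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville}, Invent. Math. \textbf{90} (1987).
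\bibitem{GrDR} A.~Grothendieck, \emph{On the de Rham cohomology of algebraic varieties}, Publ. Math. IH\'ES \textbf{29} (1966).
\bibitem{GrSC} A.~Grothendieck, \emph{Standard conjectures on algebraic cycles}, in Algebraic Geometry (Bombay, 1968), Oxford Univ. Press, 1969.
\bibitem{Jan} U.~Jannsen, \emph{Motives, numerical equivalence, and semi-simplicity}, Invent. Math. \textbf{107} (1992).
\bibitem{KM} N.~Katz and W.~Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. \textbf{23} (1974).
\bibitem{Kl68} S.~Kleiman, \emph{Algebraic cycles and the Weil conjectures}, in Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968.
\bibitem{Kl94} S.~Kleiman, \emph{The standard conjectures}, in Motives, Proc. Sympos. Pure Math. \textbf{55}, Part~1, 1994.
\bibitem{KW} T.~Kr\"amer and R.~Weissauer, \emph{Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. \textbf{24} (2015).
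\bibitem{LP} R.~Lyu and X.~Pan, \emph{Deformation of automorphisms of Hodge type}, arXiv preprint, first version 2016.
\bibitem{MP} D.~Maulik and B.~Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. \textbf{161} (2012).
\bibitem{Mil} J.~S.~Milne, \emph{Grothendieck's standard conjecture of Lefschetz type over finite fields}, arXiv:2011.06563.
\bibitem{Mor} M.~Morrow, \emph{A variational Tate conjecture in crystalline cohomology}, J. Eur. Math. Soc. \textbf{21} (2019); arXiv:1408.6783.
\bibitem{VoII} C.~Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge Univ. Press, 2003.
\bibitem{Vo13} C.~Voisin, \emph{The generalized Hodge and Bloch conjectures are equivalent for general complete intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013).
\end{thebibliography}

\end{document}
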